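\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\vp}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ub}{\bar u}
\newcommand{\fb}{\bar f}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\aconv}{aconv}

\title[Embedding into spaces with a good basis]{The Dimension Needed to Embed a
Normed Space into a Space with a Good Basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

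\begin{abstract}
Let $N(n,K)$ be the least $N$ such that every $n$-dimensional normed space embeds
isometrically into a space of dimension at most $N$ with basis constant at most $K$.
We show that $N(n,K)$ has the exact order
$n^{3/2}(\ln n)^{-1/2}\ln\frac{K}{K-1}$ for $1+e^{-n}\le K\le n^{1/2-\gamma}$.
This gives the sharp answer to Pe{\l}czy\'nski's finite dimensional embedding problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:1}

A Banach space which has no basis can often be studied by placing it inside a space
which has one. In infinite dimensions this costs nothing in size, since every separable
space embeds into $C[0,1]$. In finite dimensions there is a price. By John's theorem every
$n$-dimensional normed space has a basis with constant at most $\sqrt n$, and the random
spaces of Gluskin \cite{Gl} and Szarek \cite{Sz} show that this order cannot be improved.
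To get a bounded basis constant one has to add dimensions, and the question is how many.

The finite dimensional analogue of the embedding into $C[0,1]$ is the embedding into
$\ell_\infty^N$, for which $N$ is in general exponential in $n$. A much cheaper
construction is due to Pe{\l}czy\'nski \cite{Pe}. He writes down a basis of $X$ many
times in a row and lets each copy carry a small fraction of the identity operator. With a
basis of constant $\sqrt n$ one needs about $\sqrt n$ copies, and $X$ becomes a well
complemented subspace of a space of dimension $O(n^{3/2})$ with a good basis. For
\emph{complemented} embeddings this is the right order, by work of Mankiewicz \cite{Ma}
and of Mankiewicz and Szarek \cite{MS} (see Remark \ref{R:6.1}).

The problem for \emph{arbitrary} embeddings, and in particular the question whether a
dimension proportional to $n$ suffices, also goes back to Pe{\l}czy\'nski. Here the basis
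projections of the larger space do not induce operators on $X$, so it does not help to know
that $X$ has few operators. The closest published result we know is that of Mankiewicz and
Tomczak-Jaegermann \cite{MT}, who ruled out the dimension $(1+\vp)n$ for small $\vp>0$.

In this paper we determine the order of the required dimension $N(n,K)$, both in $n$ and
in the basis constant $K$. For $0<\gamma<1/2$ we show that, up to factors depending only
on $\gamma$,
\begin{equation}\label{E:1.1}
N(n,K)\asymp\frac{n^{3/2}}{\sqrt{\ln n}}\,\ln\frac{K}{K-1},
\quad\text{whenever }1+e^{-n}\le K\le n^{1/2-\gamma}.
\end{equation}
Thus the exponent $3/2$ remains when we give up the projection, but the bound $n^{3/2}$
does not: it can be improved by the factor $\sqrt{\ln n}$ for every space, and in general
by no more. Most of the work goes into this upper estimate.

In section \ref{S:2} we pass to the dual problem. It asks for a short sequence in $X$
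along which every vector can be expanded with bounded partial sums, where, unlike for
frames, the coefficients need not depend linearly on the vector. In section \ref{S:3} we
prove the lower estimate in \eqref{E:1.1} by counting: a random polytope has far more
vertices than a short sequence can be adapted to.

Section \ref{S:4} contains the main step, a result on arbitrary $n$-dimensional spaces.
In the Lewis position the unit ball has Euclidean radius at most $n$. We show that, modulo
small combinations of a few of its points and a subspace of small dimension, the radius is
$O(n/\sqrt{\ln n})$. In section \ref{S:5} we combine this with random orthonormal bases to
obtain the upper estimate. The last section compares the result with the complemented case
and lists some questions, among them the range of $K$ which \eqref{E:1.1} does not cover.

We work over the real field, and $B_X$ is the unit ball of $X$. The \emph{basis constant}
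of a basis $(y_j)_{j=1}^N$ is the largest norm of the projections
$\sum_{j\le N}a_jy_j\mapsto\sum_{j\le k}a_jy_j$. The coordinate functionals form a basis of
the dual space with the same constant. We write $\la\cdot,\cdot\ra$ and $|\cdot|$ for the
inner product and the Euclidean norm on $\R^n$, $P_F$ for the orthogonal projection onto a
subspace $F$, and $G$ for a standard Gaussian vector in $\R^n$. The absolutely convex hull
of $V$ is $\aconv V$. The letters $C$ and $c$ denote positive constants which may change
from line to line and which depend at most on $\gamma$. The standard facts on nets, on
concentration on the sphere and on subgaussian variables which we use can be found in
\cite{Ve}.

\section{Embeddings and representing systems}\label{S:2}

We begin by restating the problem inside the given space. We then formulate the main
result.

\begin{defin}\label{D:2.1}
Let $X$ be a finite dimensional normed space and $K\ge1$. A sequence
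$(x_j)_{j=1}^N\subset X$ is a \emph{$K$-representing system of length $N$} if for each
$x\in B_X$ there are scalars $(a_j)_{j=1}^N$ with
\[
x=\sum_{j=1}^Na_jx_j\quad\text{and}\quad
\max_{k\le N}\Big\|\sum_{j=1}^ka_jx_j\Big\|\le K.
\]
For $K>1$ we denote by $N(n,K)$ the least $N$ such that every $n$-dimensional normed space
is isometric to a subspace of a space of dimension at most $N$ which has a basis with
constant at most $K$.
\end{defin}

Part (b) of the next Proposition uses the familiar norm defined by partial sums, as in
\cite{Pe}, \cite[Theorem 2.6]{CHL} and \cite[Proposition 2.4]{CDOSZ}.

\begin{prop}\label{P:2.2}
Let $X$ be a finite dimensional normed space.
\begin{enumerate}
\item[a)] If $X^*$ is $D$-isomorphic to a subspace of an $N$-dimensional space $Y$ having
a basis with constant at most $K$, then $X$ has a $DK$-representing system of length $N$.
\item[b)] If $X$ has a $K$-representing system of length $N$, then $X^*$ is isometric to a
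subspace of a space of dimension at most $N$ having a basis with constant at most $K$.
\end{enumerate}
Hence $N(n,K)$ is the least $N$ such that every $n$-dimensional space has a
$K$-representing system of length at most $N$.
\end{prop}

\begin{proof}
(a) Let $U:X^*\to Y$ satisfy $\|f\|\le\|Uf\|\le D\|f\|$. Then $\|U^*\|\le D$ and, by the
Hahn--Banach theorem, $U^*(B_{Y^*})\supset B_X$. So the image of the dual basis under $U^*$
is $DK$-representing.

(b) We delete the $x_j$ which are zero and let $Z$ be $\R^N$ with the norm
\[
\|a\|_Z=\max\Big\{\Big\|\sum_{j=1}^Na_jx_j\Big\|,\
\frac1K\max_{k\le N}\Big\|\sum_{j=1}^ka_jx_j\Big\|\Big\}.
\]
Its unit vector basis has constant at most $K$, and $a\mapsto\sum a_jx_j$ maps $B_Z$ onto
$B_X$. The adjoint of this map embeds $X^*$ isometrically into $Z^*$.
\end{proof}

The dependence on $K$ comes from Pe{\l}czy\'nski's repetition argument, applied with steps
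of decreasing size.

\begin{prop}\label{P:2.3}
Let $1<K\le K_1$. If $X$ has a $K_1$-representing system of length $N$, then it has a
$K$-representing system of length at most $2NK_1\ln\frac K{K-1}$.
\end{prop}

\begin{proof}
Put $t_0=0$ and $t_{i+1}=\min\{1,\,t_i+(K-t_i)/K_1\}$. As long as $t_i<1$ we have
$K-t_i\le Ke^{-i/K_1}$. Thus $t_T=1$ for $T=\lceil K_1\ln\frac K{K-1}\rceil$. Repeat the
system $T$ times and, given $x\in B_X$, use the $i$-th copy to represent
$(t_i-t_{i-1})x$. The partial sums which end in that copy have norm at most
$t_{i-1}+K_1(t_i-t_{i-1})\le K$. Finally $K_1\ln\frac K{K-1}\ge K_1/K\ge1$, so that
$T\le2K_1\ln\frac K{K-1}$.
\end{proof}

\begin{thm}\label{T:2.4}
There is a universal $c>0$, and for each $0<\gamma<1/2$ there is a $C_\gamma<\infty$, so
that for all $n\ge2$
\begin{align}
N(n,K)&\ge c\,\frac{n^{3/2}}{\sqrt{\ln n}}\,\ln\frac K{K-1},
&&\text{whenever }K\ge1+e^{-n},\label{E:2.4.1}\\
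N(n,K)&\le C_\gamma\frac{n^{3/2}}{\sqrt{\ln n}}\,\ln\frac K{K-1},
&&\text{whenever }1<K\le n^{1/2-\gamma}.\label{E:2.4.2}
\end{align}
\end{thm}

\begin{remark}\label{R:2.5}
It is enough to prove Theorem \ref{T:2.4} for large $n$. Indeed, for bounded $n$,
\eqref{E:2.4.1} follows from $N(n,K)\ge n$ and $\ln\frac K{K-1}\le n+1$, while
\eqref{E:2.4.2} follows by applying Proposition \ref{P:2.3} to a basis with constant at
most $\sqrt n$.
\end{remark}

\section{A random polytope}\label{S:3}

The example for \eqref{E:2.4.1} is a random space of the kind introduced by Gluskin
\cite{Gl}. We need to know that no orthogonal projection of large rank behaves atypically
on more than a few of its vertices. Throughout this section $n$ is large,
\[
M=n^5\quad\text{and}\quad\delta=7\sqrt{\frac{\ln n}{n}}.
\]

\begin{lem}\label{L:3.1}
There are unit vectors $g_1,\dots,g_M$ spanning $\R^n$ with the following property. For
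every orthogonal projection $Q$ of rank at least $n/2$, all but at most $3n^2$ indices $i$
satisfy
\begin{equation}\label{E:3.1.1}
\la Qg_i,g_i\ra\ge\tfrac14\quad\text{and}\quad
|\la Qg_i,g_j\ra|\le2\delta\ \text{ for all }j\ne i.
\end{equation}
\end{lem}

\begin{proof}
Choose the $g_i$ independently and uniformly on the sphere. They span $\R^n$ almost surely.
In the set of projections under consideration fix a $\delta$-net for the operator norm with
at most $(3/\delta)^{n^2}\le n^{n^2}$ elements.

Suppose that \eqref{E:3.1.1} fails for some $Q$ and $3n^2$ indices, and let $Q'$ be an
element of the net with $\|Q-Q'\|\le\delta$. For each of these indices $i$ we can choose
$j(i)\ne i$ so that
\begin{equation}\label{E:3.1.2}
\la Q'g_i,g_i\ra<\tfrac13\quad\text{or}\quad|\la g_i,Q'g_{j(i)}\ra|>\delta.
\end{equation}
No subgraph of the graph with the edges $\{i,j(i)\}$ has more edges than vertices, so this
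graph is $3$-colorable. Hence there is a set $I$ of $n^2$ such indices with
$j(I)\cap I=\emptyset$.

Now fix $Q'$, $I$ and $j|_I$, and condition on $(g_j)_{j\notin I}$. The events
\eqref{E:3.1.2}, $i\in I$, are then independent, and each has probability at most
$2e^{-cn}+2e^{-n\delta^2/2}\le n^{-20}$. There are at most
$n^{n^2}M^{2n^2}=n^{11n^2}$ choices of $Q'$, $I$ and $j|_I$. So the conclusion fails with
probability at most $n^{-9n^2}$.
\end{proof}

\begin{proof}[Proof of \eqref{E:2.4.1}]
Let $X$ be $\R^n$ with the unit ball $\aconv\{g_1,\dots,g_M\}$, and let $(x_j)_{j=1}^N$ be
$K$-representing in $X$. Cut this sequence into $L$ consecutive pieces of length at most
$n/2$. Since $N\ge n$, we can take $L\le4N/n$. If $L>n^2$, then $N>n^3/4$, and we are done
because $\ln\frac K{K-1}\le n+1$.

Assume that $L\le n^2$. Let $E_l$ be the span of the $l$-th piece and $Q_l=P_{E_l^\perp}$.
As $3n^2L<M$, there is an index $i$ which satisfies \eqref{E:3.1.1} for each of
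$Q_1,\dots,Q_L$. Taking the inner product with $Q_lg_i$ we see that
\begin{equation}\label{E:3.2}
|\mu_i|\le8\delta\sum_{j\ne i}|\mu_j|,\quad\text{whenever }
\sum_{j=1}^M\mu_jg_j\in E_l\text{ for some }l\le L.
\end{equation}

Represent $g_i$ along $(x_j)$, and let $0=y_0,y_1,\dots,y_L=g_i$ be the partial sums at
the cuts. Write $y_l=\sum_j\mu_j^{(l)}g_j$ with $\sum_j|\mu_j^{(l)}|\le K$, taking for
$\mu^{(0)}$ the zero vector and for $\mu^{(L)}$ the $i$-th unit vector. The numbers
$d_l=K-\mu_i^{(l)}$ satisfy
\[
d_0=K,\qquad d_L=K-1\qquad\text{and}\qquad d_l\ge\sum_{j\ne i}|\mu^{(l)}_j|.
\]
Since $y_l-y_{l-1}\in E_l$, \eqref{E:3.2} gives $d_{l-1}-d_l\le8\delta(d_{l-1}+d_l)$.
Therefore
\[
\ln\frac K{K-1}\le L\ln\frac{1+8\delta}{1-8\delta}\le17\delta L\le\frac{68\,\delta N}{n},
\]
which is \eqref{E:2.4.1}.
\end{proof}

The space $X$ does not depend on $K$. So Proposition \ref{P:2.2}(a) and the inequality
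$\ln\frac K{K-1}\ge\frac1K$ give the following isomorphic version.

\begin{cor}\label{C:3.2}
There is an $n$-dimensional subspace of $\ell_\infty^{n^5}$ so that, whenever it is
$D$-isomorphic to a subspace of an $N$-dimensional space having a basis with constant $K$,
we have $DKN\ge c\,n^{3/2}/\sqrt{\ln n}$.
\end{cor}

\section{Sparse approximation in the Lewis position}\label{S:4}

We now turn to an arbitrary $n$-dimensional space $X$. It suffices to prove
\eqref{E:2.4.2} for $\gamma\le1/4$. In this section and the next we fix such a $\gamma$,
assume that $n$ is large depending on $\gamma$, and put
\begin{equation}\label{E:4.0}
\beta=\ln n,\qquad\rho=\frac n{\sqrt\beta},\qquad R=n^{\gamma/10}.
\end{equation}

The following combines Lewis' theorem, applied to the $\ell$-norm as was done by Figiel and
Tomczak-Jaegermann, with Pisier's estimate of the $K$-convexity constant.

\begin{thm}\label{T:4.1}{\rm(see \cite[Chapters 2 and 3]{Pi})}
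We can identify $X$ with $(\R^n,\|\cdot\|)$ in such a way that $\E\|G\|^2=1$,
\begin{equation}\label{E:4.1.1}
|\tr T|\le n\,(\E\|TG\|^2)^{1/2}\quad\text{for all linear }T:\R^n\to\R^n,
\end{equation}
and $\E\sup_{x\in B_X}\la x,G\ra\le Cn\ln n$.
\end{thm}

We fix this identification. From $\E\|G\|^2=1$, and from \eqref{E:4.1.1} for operators of
rank one, we get
\begin{equation}\label{E:4.1.2}
\|x\|\le|x|\le n\|x\|,\quad\text{for }x\in X.
\end{equation}
By Sudakov's inequality \cite[Chapter 5]{Pi} there are, for $i=0,1,\dots$, sets
$\cN_i\subset B_X$ with
\begin{equation}\label{E:4.1.3}
\ln\#\cN_i\le C4^i\beta^3\quad\text{and}\quad
\min_{y\in\cN_i}|x-y|\le2^{-i}\rho\ \text{ for all }x\in B_X.
\end{equation}
We will also use the Gaussian Kahane inequality
$(\E\|TG\|^p)^{1/p}\le C\sqrt p\,\E\|TG\|$, for $p\ge1$.

For a subspace $F\subset\R^n$ we define an inner product which discounts $F$ by
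\[
\la x,y\ra_F=\la P_{F^\perp}x,P_{F^\perp}y\ra+\beta^{-1}\la P_Fx,P_Fy\ra .
\]
Its norm $|\cdot|_F$ is dominated by $|\cdot|$ and decreases when $F$ is enlarged.

The factor $n$ in \eqref{E:4.1.2} is attained, up to a constant, by the unit vectors of
$\ell_1^n$. Our goal is to show that the long vectors of $B_X$ are always accounted for by
a small set.

\begin{thm}\label{T:4.2}
There are a set $V\subset B_X$ with $\#V\le nR^5$ and a subspace $F$ with
$\dim F\le n/\beta$, so that for every $x\in B_X$ there is an $s\in R\aconv V$ with
$|x-s|_F\le C\rho$.
\end{thm}

The gain of $\sqrt\beta$ comes from the next lemma, which says that points of $B_X$ cannot
correlate strongly with a large, well spread family of almost orthogonal vectors. The
device of isolating a linear term by a signed combination of positive densities is borrowed
from Pisier's proof of the $K$-convexity estimate \cite[Chapter 2]{Pi}.

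\begin{lem}\label{L:4.3}
Let $A\subset B_X$ be finite and let $\pi$ be a positive measure on $A$ of mass at most
$1$. For $x\in A$ let $|v(x)|\le1$ and $w(x)=P_Ev(x)$, where $E$ is a subspace of $\R^n$.
Assume that
\begin{enumerate}
\item[a)] $\iint\la w(x),w(y)\ra^2\,d\pi(x)\,d\pi(y)\le\beta^{10}/n$, and
\item[b)] $|\la v(x),v(y)\ra|\le\beta^{-9/8}$ outside a set of pairs $(x,y)$ of
$\pi\times\pi$-measure at most $1/(nR)$.
\end{enumerate}
Then for every function $\omega:A\to\R$
\[
\int\omega(x)\la x,w(x)\ra\,d\pi(x)\le C\rho\,\|\omega\|_{L_2(\pi)}.
\]
\end{lem}

\begin{proof}
Define $t>0$ by $e^{2t^2}=R$, so that $t^2=\gamma\beta/20$. Let $d=49$. By solving a
Vandermonde system we find $b_1,\dots,b_d$ for which the numbers
$m_j=\sum_lb_l(l/d)^j$ satisfy $m_1=1$, and $m_j=0$ for $j=0$ and for $2\le j<d$. Note that
$|m_j|\le\sum_l|b_l|\le C$ for all $j$. With $t_l=tl/d$ consider, for $x\in A$, the random
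variables
\[
h_x=\sum_{l=1}^db_l\exp\big(t_l\la w(x),G\ra-\tfrac12t_l^2|w(x)|^2\big)
\quad\text{and}\quad\eta_x=h_x-t\la w(x),G\ra .
\]
Then $\E|h_x|\le C$, and a Gaussian integration gives
\[
\kappa(x,y):=\E\,\eta_x\eta_y=\sum_{j\ge d}\frac{m_j^2\,t^{2j}}{j!}\la w(x),w(y)\ra^j .
\]
The kernel $\la v(x),v(y)\ra-\la w(x),w(y)\ra$ is positive semidefinite. By Schur's product
theorem the same is true of $\kappa'-\kappa$, where
\[
\kappa'(x,y)=\sum_{j\ge d}\frac{m_j^2\,t^{2j}}{j!}\la w(x),w(y)\ra\,\la v(x),v(y)\ra^{j-1}.
\]
We always have $|\kappa'|\le Ce^{t^2}=C\sqrt R$. Outside the exceptional set in (b) we have
$t^2|\la v(x),v(y)\ra|\le\beta^{-1/8}$, and thus
\[
|\kappa'(x,y)|\le C\beta^{1-(d-1)/8}|\la w(x),w(y)\ra|=C\beta^{-5}|\la w(x),w(y)\ra| .
\]
Together with (a) this yields
\begin{equation}\label{E:4.3.1}
\iint\kappa'(x,y)^2\,d\pi(x)\,d\pi(y)\le\frac Cn .
\end{equation}

Let $P$ be the orthogonal projection of $L_2(\pi)$ onto the space of the functions
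$x\mapsto\omega(x)f(x)$, $f\in X^*$. Its rank is at most $n$. We regard $\eta=(\eta_x)$ as
a random element of $L_2(\pi)$, and $\kappa$, $\kappa'$ as integral operators. By
\eqref{E:4.3.1} and the Cauchy--Schwarz inequality for the Hilbert--Schmidt norm,
\[
\E\|P\eta\|^2_{L_2(\pi)}=\tr(P\kappa)\le\tr(P\kappa')\le\sqrt n\,\|\kappa'\|_{HS}\le C .
\]
Since $|f(x)|\le1$ for $x\in A$ and $f\in B_{X^*}$, we also have
\[
\Big\|\int\omega(x)\eta_x\,x\,d\pi\Big\|
=\sup_{f\in B_{X^*}}\int\eta_x\,\omega(x)f(x)\,d\pi
\le\|P\eta\|_{L_2(\pi)}\|\omega\|_{L_2(\pi)} .
\]
Define the operator $T$ by $Tz=\int\omega(x)\la w(x),z\ra\,x\,d\pi$. It follows that
\[
t\,\E\|TG\|\le\int|\omega(x)|\,\E|h_x|\,d\pi
+\E\Big\|\int\omega(x)\eta_x\,x\,d\pi\Big\|\le C\|\omega\|_{L_2(\pi)} .
\]
The integral to be estimated is $\tr T$. By \eqref{E:4.1.1} and Kahane's inequality it is
at most $C(n/t)\|\omega\|_{L_2(\pi)}$, and $n/t\le C\rho$.
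\end{proof}

To find vectors $v(x)$ as in Lemma \ref{L:4.3} we first remove from the points of $B_X$
the parts which many of them have in common. Let $S\subset B_X$ be finite and nonempty, let
$\pi$ be the uniform probability on $S$, and put $m=nR^2$. For $s:S\to\R^n$ define
\[
[s]=\inf\sum_i\Big(\|a_i\|_{L_1(\pi)}+\frac1m\|a_i\|_{L_\infty(\pi)}\Big),
\]
the infimum being taken over all finite representations $s(x)=\sum_ia_i(x)z_i$ with
$z_i\in B_X$. This is a norm. It dominates $\int\|s(x)\|\,d\pi$, and it does not increase
when $s$ is multiplied by a function with values in $[0,1]$.

We shall approximate the identity map of $S$ by least squares with the penalty
$2\lambda[s]$, in the manner of the $K$-functional of interpolation theory. A single
residual need not be close enough to orthogonal for our purpose. The point of the proof is
that averaging the residuals over $J$ dyadic values of $\lambda$ gains a factor $J^2$.

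\begin{prop}\label{P:4.4}
There are a subspace $F$ with $\dim F\le n/\beta^5$ and a map $s:S\to\R^n$ so that
\[
[s]\le\tfrac12\beta\sqrt R\quad\text{and}\quad\int|x-s(x)|_F^2\,d\pi\le C\rho^2 .
\]
\end{prop}

\begin{proof}
Let $J=\lfloor\frac18\log_2R\rfloor$, so that $J\ge c\beta$ and $4J+1\le\beta$. For
$0\le j\le4J$ and a subspace $F$ put $\lambda_j=2^{-j}\rho^2$ and
\begin{equation}\label{E:4.4.1}
\phi_j(F)=\min_s\Big(\int|x-s(x)|_F^2\,d\pi+2\lambda_j[s]\Big).
\end{equation}
Taking $s=0$ shows that $\phi_j(F)\le n^2$.

\smallskip
\emph{Choice of $F$.} Let $k=\lfloor n/\beta^8\rfloor$ and start with $F=\{0\}$. As long as
there is a subspace $F'\perp F$ with $\dim F'\le k$ and
\[
\sum_j\phi_j(F+F')<\sum_j\phi_j(F)-n^2/\beta^2,
\]
we replace $F$ by $F+F'$. This stops after at most $\beta^3$ steps, and then
$\dim F\le n/\beta^5$. We fix this $F$, write $\phi_j=\phi_j(F)$, let $s_j$ be a minimizer
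in \eqref{E:4.4.1}, and put $u_j(x)=x-s_j(x)$. For $F'\perp F$ we have
$|u|^2_{F+F'}=|u|_F^2-(1-\beta^{-1})|P_{F'}u|^2$. Using $s_j$ as a competitor for
$\phi_j(F+F')$ we therefore get
\begin{equation}\label{E:4.4.2}
\sum_j\int|P_{F'}u_j|^2\,d\pi\le\frac{2n^2}{\beta^2},
\quad\text{whenever }F'\perp F\text{ and }\dim F'\le k .
\end{equation}
Since $[s_{4J}]\le n^2/(2\lambda_{4J})\le\frac12\beta\sqrt R$, it remains to show that
$\phi_{4J}\le C\rho^2$. We may assume that $\phi_{4J}\ge\rho^2$.

\smallskip
\emph{Consequences of minimality.} Using $s_j$ as a competitor for $\phi_{j+1}$ gives
\begin{equation}\label{E:4.4.3}
\lambda_j[s_j]\le\phi_j-\phi_{j+1}.
\end{equation}
Multiplying $s_j$ at a single point $x$ by a number slightly less than $1$ shows that
$\la u_j(x),s_j(x)\ra_F\ge0$. Thus
\begin{equation}\label{E:4.4.4}
\la x,u_j(x)\ra_F\ge|u_j(x)|_F^2,\quad\text{and in particular }|u_j(x)|_F\le n .
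\end{equation}
Let $z\in B_X$ and $a:S\to\R$. Adding a small multiple of $a(\cdot)z$ to $s_j$ gives
\[
\int a(x)\la u_j(x),z\ra_F\,d\pi\le\lambda_j\big(\|a\|_{L_1}+\|a\|_{L_\infty}/m\big).
\]
Take for $a$ the sign of $\la u_j(x),z\ra_F$ on the set where its modulus exceeds
$2\lambda_j$, and $0$ elsewhere. By homogeneity we obtain
\begin{equation}\label{E:4.4.5}
\pi\big\{x:|\la u_j(x),z\ra_F|>2\lambda_j\|z\|\big\}\le\frac1m,\quad\text{for all }z\in X .
\end{equation}

\smallskip
\emph{Averaging.} As $\phi_0\le n^2\le\beta\phi_{4J}$, there is an $i\in\{0,J,2J,3J\}$ with
$\phi_i\le\beta^{1/4}\Lambda$, where $\Lambda=\phi_{i+J}\ge\phi_{4J}\ge\rho^2$. From now on
$j$ and $l$ range over $\{i,\dots,i+J-1\}$. By \eqref{E:4.4.3} we have
$\sum_j\lambda_j[s_j]\le\beta^{1/4}\Lambda$. Define on $S$
\[
\ub=\frac1J\sum_ju_j,\qquad
\omega=\Big(\frac1J\sum_j|u_j|_F^2\Big)^{1/2},\qquad
b=\sum_j\lambda_j\|u_j\|,
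\]
and put $\Omega=\int\omega^2\,d\pi$. By \eqref{E:4.4.4},
\begin{equation}\label{E:4.4.6}
|\ub(x)|_F\le\omega(x)\le n\quad\text{and}\quad\la x,\ub(x)\ra_F\ge\omega(x)^2 .
\end{equation}
Moreover,
\begin{align}
\Omega&=\frac1J\sum_j\big(\phi_j-2\lambda_j[s_j]\big)
\ge\Lambda-\frac{2\beta^{1/4}\Lambda}{J}\ge\frac\Lambda2,\label{E:4.4.7}\\
\int b\,d\pi&\le\sum_j\lambda_j\big(1+[s_j]\big)
\le2\rho^2+\beta^{1/4}\Lambda\le4\beta^{1/4}\Omega .\label{E:4.4.8}
\end{align}

We estimate $\la u_j(x),u_l(y)\ra_F$ by \eqref{E:4.4.5}. If $j\ge l$ we use it with
$z=u_l(y)$, and if $j<l$ we exchange the roles of the two factors. Since
$\sum_{j\ge l}\lambda_j\le2\lambda_l$, summation over $j$ and $l$ gives
\begin{equation}\label{E:4.4.9}
|\la\ub(x),\ub(y)\ra_F|\le\frac{4\,(b(x)+b(y))}{J^2}
\end{equation}
outside a set of pairs of measure at most $J^2/m\le1/(nR)$.

\smallskip
\emph{Application of Lemma \ref{L:4.3}.} Let
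\[
A=\big\{x\in S:\ \omega(x)\ge\rho/4\ \text{ and }\ b(x)\le32\beta^{1/4}\omega(x)^2\big\}.
\]
By \eqref{E:4.4.7} and \eqref{E:4.4.8}, each of the two conditions removes at most
$\Omega/8$ from the integral of $\omega^2$. Hence $\int_A\omega^2\,d\pi\ge\frac34\Omega$.

The positive operator $\Sigma=\int P_{F^\perp}\ub\otimes P_{F^\perp}\ub\,d\pi$ has trace at
most $n^2$. Let $F'$ be the span of its eigenvectors with eigenvalue greater than $n^2/k$.
Then $F'\perp F$ and $\dim F'\le k$. Put $E=(F+F')^\perp$ and, for $x\in A$,
\[
v(x)=\frac{(P_{F^\perp}+\beta^{-1/2}P_F)\,\ub(x)}{\omega(x)},\qquad
w(x)=P_Ev(x)=\frac{P_E\ub(x)}{\omega(x)} .
\]
By \eqref{E:4.4.6}, $|v(x)|\le1$. The operator $\Gamma=\int_Aw\otimes w\,d\pi$ has trace at
most $1$ and norm at most $16\rho^{-2}n^2/k\le\beta^{10}/n$. The integral in condition (a)
equals $\tr\Gamma^2$, so (a) holds. For $x,y\in A$ we have
$\omega(x)/\omega(y)\le4\sqrt\beta$. Thus, for the pairs satisfying \eqref{E:4.4.9},
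\[
|\la v(x),v(y)\ra|=\frac{|\la\ub(x),\ub(y)\ra_F|}{\omega(x)\omega(y)}
\le\frac{C\beta^{3/4}}{J^2}\le C\beta^{-5/4}\le\beta^{-9/8},
\]
and (b) holds as well. Lemma \ref{L:4.3} now yields
\begin{equation}\label{E:4.4.10}
\int_A\la x,P_E\ub(x)\ra\,d\pi\le C\rho\sqrt\Omega .
\end{equation}

Finally we write
\[
\la x,\ub\ra_F=\la x,P_E\ub\ra+\beta^{-1}\la x,P_F\ub\ra+\la x,P_{F'}\ub\ra
\]
and recall that $|x|\le n$. The second term is at most
$n\beta^{-1/2}|\ub|_F\le\rho\,\omega$. By \eqref{E:4.4.2} and convexity,
$\int|P_{F'}\ub|^2d\pi\le n^2/\beta^2$, so the third term has $L_1(\pi)$-norm at most
$n^2/\beta=\rho^2$. With \eqref{E:4.4.6} and \eqref{E:4.4.10} we arrive at
\[
\tfrac34\Omega\le\int_A\la x,\ub(x)\ra_F\,d\pi\le C\rho\sqrt\Omega+\rho^2 .
\]
Therefore $\phi_{4J}\le\Lambda\le2\Omega\le C\rho^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:4.2}]
Let $S\subset B_X$ be finite and nonempty, and let $F$ and $s$ be given by Proposition
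\ref{P:4.4}. We first reduce the number of vectors used by $s$, following Maurey's
empirical method. (If $s=0$ we simply take $\tilde s=0$ and $\mu=0$ below.) Put
$D=\beta\sqrt R$ and write $s=\sum_ia_iz_i$, where $z_i\in B_X$, $a_i\ne0$,
\[
\sum_i\|a_i\|_{L_1}\le D\quad\text{and}\quad\sigma:=\sum_i\|a_i\|_{L_\infty}\le mD .
\]
Draw $M=\lfloor nR^4\rfloor$ independent indices $i_1,\dots,i_M$ with the probabilities
$p_i=\|a_i\|_{L_\infty}/\sigma$, and let
\[
\tilde s(x)=\frac1M\sum_{l=1}^M\frac{a_{i_l}(x)}{p_{i_l}}z_{i_l},\qquad
\mu(x)=\frac1M\sum_{l=1}^M\frac{|a_{i_l}(x)|}{p_{i_l}} .
\]
Then $\E\tilde s=s$, $\E\int\mu\,d\pi\le D$, and
\[
\E\int|\tilde s-s|^2\,d\pi\le\frac{n^2}M\sum_i\frac{\|a_i\|_{L_2}^2}{p_i}
\le\frac{n^2mD^2}{M}\le\rho^2 .
\]
So $\E\int|x-\tilde s(x)|_F^2\,d\pi\le C_1\rho^2$ for a constant $C_1$, and for some choice
of the indices
\[
\int\Big(\frac{|x-\tilde s(x)|_F^2}{C_1\rho^2}+\frac{\mu(x)}D\Big)d\pi\le2 .
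\]
The integrand is at most $4$ on at least half of $S$. Since $4D\le R$, these points lie
within $|\cdot|_F$-distance $2\sqrt{C_1}\,\rho$ of $R\aconv\{z_{i_1},\dots,z_{i_M}\}$.

We apply this to $S=\cN_0$, then to the points which are left over, and so on. By
\eqref{E:4.1.3} no point is left after $C\beta^3$ rounds. Let $V$ be the set of all the
selected vectors, and let $F$ now be the sum of all the subspaces. Then
$\#V\le C\beta^3nR^4\le nR^5$ and $\dim F\le Cn/\beta^2\le n/\beta$. The conclusion holds
for all $x\in\cN_0$, and hence, after increasing the constant by $1$, for all $x\in B_X$.
\end{proof}

\section{Short representing systems}\label{S:5}

It remains to represent the remainders $x-s$ of Theorem \ref{T:4.2}. We use the fact that
the expansion of a vector $y$ in a random orthonormal basis stays close to the segment from
$0$ to $y$.

\begin{lem}\label{L:5.1}
Let $E\subset\R^n$ be a subspace of dimension $k\ge2$, and let $(e_i)_{i=1}^k$ be a Haar
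distributed orthonormal basis of $E$. For $y\in E$ put
\[
f_E(y)=\max_{0\le j\le k}\Big\|\sum_{i=1}^j\la y,e_i\ra e_i-\frac jk\,y\Big\| .
\]
Then $(\E f_E(y)^p)^{1/p}\le C\sqrt{p/k}\,|y|$ for all $p\ge2$.
\end{lem}

\begin{proof}
Assume that $|y|=1$. The vectors $\la y,e_i\ra e_i-y/k$ are exchangeable and add up to $0$.
If $Z_j$ denotes the sum of the first $j$ of them, then $(Z_j/(k-j))_{j<k}$ is therefore a
martingale. Let $h=\lceil k/2\rceil$. Doob's inequality, applied to the basis and to the
basis in reverse order, gives $(\E f_E(y)^p)^{1/p}\le C(\E\|Z_h\|^p)^{1/p}$. We can write
\[
Z_h=(\alpha-h/k)\,y+\sqrt{\alpha(1-\alpha)}\;\theta,
\]
where $\alpha=\sum_{i\le h}\la y,e_i\ra^2$ and $\theta$ is uniformly distributed on the
Euclidean unit sphere of $E'=E\cap y^\perp$. By concentration on the sphere,
$(\E|\alpha-h/k|^p)^{1/p}\le C\sqrt{p/k}$, and $\|y\|\le1$ by \eqref{E:4.1.2}. Writing
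$P_{E'}G$ in polar coordinates we obtain
\[
\sqrt{k-1}\,(\E\|\theta\|^p)^{1/p}\le(\E\|P_{E'}G\|^p)^{1/p}
\le(\E\|G\|^p)^{1/p}\le C\sqrt p ,
\]
which finishes the proof.
\end{proof}

Fix $V$ and $F$ as in Theorem \ref{T:4.2}. After enlarging $F$ we can assume that its
dimension is $k=\lfloor n/\beta\rfloor$. The projection $P_F$ may have a large norm on $X$.
For this reason we shall move through $F$ and through $F^\perp$ at the same time.

\begin{prop}\label{P:5.2}
There are a random sequence in $X$ of length at most $2n$, which we call a \emph{block},
and a random seminorm $f\le5|\cdot|$ on $X$ with the following properties.
\begin{enumerate}
\item[a)] Every $u\in X$ is a linear combination of the block all of whose partial sums
have norm at most $\|u\|+f(u)$.
\item[b)] $(\E f(u)^p)^{1/p}\le C\sqrt{p/n}\,|u|_F$ for all $u\in X$ and $p\ge2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $q=\lceil\beta\rceil$. We form two lists. The first is a random orthonormal basis of
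$F^\perp$, and its $j$-th term is given the label $j/(n-k)$. The second is a random
orthonormal basis of $F$ repeated $q$ times, and its $j$-th term is given the label
$j/(qk)$. The block is obtained by merging the two lists in increasing order of the labels.
Its length is $n+(q-1)k\le2n$.

For $u\in X$ let $y=P_{F^\perp}u$ and $z=P_Fu$, and define
\[
f(u)=f_{F^\perp}(y)+\frac1qf_F(z)+\frac{|u|_F}{\sqrt n}.
\]
By \eqref{E:4.1.2}, $f(u)\le5|u|$. Part (b) follows from Lemma \ref{L:5.1}, because
$|y|\le|u|_F$, $|z|\le\sqrt\beta\,|u|_F$ and $q\sqrt k\ge c\sqrt{\beta n}$.

To prove (a), expand $y$ along the first list and $z/q$ along each of the $q$ bases in the
second list. If a partial sum contains $j$ terms of the first list and $j'$ terms of the
second, then $\tau=j/(n-k)$ and $\tau'=j'/(qk)$ differ by at most $2/n$. This partial sum
is within $f_{F^\perp}(y)+f_F(z)/q$ of $\tau y+\tau'z$, and
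\[
\|\tau y+\tau'z\|\le\|u\|+\frac2n|z|\le\|u\|+\frac{|u|_F}{\sqrt n}.\qedhere
\]
\end{proof}

A single block cannot be expected to suit all vectors. The next result shows that we can
fix a few blocks so that each remainder is served well by half of them.

\begin{prop}\label{P:5.3}
Let $L=\lceil\beta^5\rceil$. There are $L$ blocks, with seminorms $f_1,\dots,f_L$, so that
$\fb=\frac1L\sum_lf_l$ has the following property. Every $x\in B_X$ can be written as
$x=s+u$ with $s\in R\aconv V$ and $\fb(u)\le C\sqrt{n/\beta}$.
\end{prop}

\begin{proof}
Choose the blocks independently. By Proposition \ref{P:5.2}(b) and Hoeffding's inequality
for subgaussian variables, we have for each fixed $u$ and each $h\ge1$
\begin{equation}\label{E:5.3.1}
\Prob\Big(\fb(u)>C\big(1+\sqrt{h/L}\,\big)\frac{|u|_F}{\sqrt n}\Big)\le e^{-h}.
\end{equation}
For each $y\in\cN_0$ fix $s(y)\in R\aconv V$ with $|y-s(y)|_F\le C\rho$. Put
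$h_i=C_24^i\beta^3$. We apply \eqref{E:5.3.1} with $h=h_0$ to the vectors $y-s(y)$,
$y\in\cN_0$, and, for $i\ge1$, with $h=h_i$ to the vectors in $\cN_i-\cN_{i-1}$. If $C_2$
is large enough, then by \eqref{E:4.1.3} the probabilities add up to less than $1$. We fix
blocks for which none of these events occurs.

Let $x\in B_X$ and $I=\lceil\log_2n\rceil$, and choose $y_i\in\cN_i$ with
$|x-y_i|\le2^{-i}\rho$. Put $s=s(y_0)$ and
\[
u=x-s=\big(y_0-s(y_0)\big)+\sum_{i=1}^I(y_i-y_{i-1})+(x-y_I).
\]
Then
\[
\fb(u)\le\frac{C\rho}{\sqrt n}\sum_{i=0}^I2^{-i}\Big(1+\frac{2^i\beta^{3/2}}{\sqrt L}\Big)
+\frac{5\rho}n\le\frac{C\rho}{\sqrt n}=C\sqrt{n/\beta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{E:2.4.2}]
Let $K_0=n^{1/2-\gamma}$. Since $\gamma\le1/4$, we have $R\le K_0$. Put
\[
T=\Big\lceil\frac{\sqrt{n/\beta}}{LK_0}\Big\rceil .
\]
Our system consists of the elements of $V$, followed by $T$ copies of the $L$ blocks of
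Proposition \ref{P:5.3}. Its length is at most
\begin{equation}\label{E:5.4}
nR^5+2nLT\le n^{1+\gamma/2}+2nL+\frac{2n^{1+\gamma}}{\sqrt\beta}
\le\frac{3n^{1+\gamma}}{\sqrt\beta}.
\end{equation}

Let $x=s+u\in B_X$ be decomposed as in Proposition \ref{P:5.3}, so that $\|u\|\le R+1$. We
represent $s$ along $V$, with partial sums of norm at most $R$. By Markov's inequality, the
number $r$ of the $LT$ blocks whose seminorm at $u$ is at most $2\fb(u)$ satisfies
$r\ge LT/2$. Along each of these blocks we represent $u/r$ by Proposition \ref{P:5.2}(a),
and in the other blocks we take all coefficients to be zero. Every partial sum of the
resulting representation of $x$ has norm at most
\[
R+\frac{r-1}r\|u\|+\frac{\|u\|+2\fb(u)}r\le2R+1+\frac{4\fb(u)}{LT}\le C_3K_0,
\]
for a constant $C_3\ge1$. Thus the system is $C_3K_0$-representing. If $1<K\le K_0$, then
Proposition \ref{P:2.3} and \eqref{E:5.4} provide a $K$-representing system of length at
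most
\[
6C_3\frac{n^{3/2}}{\sqrt\beta}\ln\frac K{K-1}.
\]
As $X$ was arbitrary, Proposition \ref{P:2.2} gives \eqref{E:2.4.2}, and Theorem
\ref{T:2.4} is proved.
\end{proof}

\section{Concluding remarks and open problems}\label{S:6}

The coefficients in section \ref{S:5} depend on $x$ in a nonlinear way, both through $s$
and through the choice of the blocks. Known results imply that this cannot be avoided.

\begin{remark}\label{R:6.1}
By a theorem of Mankiewicz (see \cite[Theorem 2.1]{MS}) there is a space
$X_n=(\R^n,\|\cdot\|)$ with the following property. For each operator $T$ on $X_n$ there
are a scalar $\lambda(T)$ and a subspace of dimension greater than $7n/8$ on which
\[
|Tx-\lambda(T)x|\le Cn^{-1/2}\|T\|\,|x| .
\]
Suppose that $X_n$ has a $K$-representing system of length $N$ with linear coefficients,
that is, a Schauder frame whose partial sum operators $T_0=0,T_1,\dots,T_N=\mathrm{Id}$
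have norm at most $K$. If $|j-j'|\le n/2$, then the subspaces belonging to $T_j$ and
$T_{j'}$ and the kernel of $T_j-T_{j'}$ have a nonzero vector in common. Hence
$|\lambda(T_j)-\lambda(T_{j'})|\le2CK/\sqrt n$, and it follows that $N\ge cn^{3/2}/K$.

On the other hand, Proposition \ref{P:2.3} preserves linearity of the coefficients, and it
can be applied to a basis with constant at most $\sqrt n$. So for fixed $K>1$ the worst
case for frames, and thereby for complemented embeddings, has the order $n^{3/2}$. In view
of Theorem \ref{T:2.4}, asking for a bounded projection costs precisely a factor of order
$\sqrt{\ln n}$.
\end{remark}

For $K\ge\sqrt n$ we have $N(n,K)=n$. Our upper estimate does not cover the transition to
this range, because the proof needs $R$ to exceed several powers of $\ln n$.

\begin{prob}\label{Prob:6.2}
Let $2\le\lambda\le\sqrt n/2$. Is $N(n,\sqrt n/\lambda)$ of the order
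$n\lambda/\sqrt{\ln\lambda}$, with universal constants?
\end{prob}

Theorem \ref{T:2.4} holds equally for quotients in place of subspaces, by duality. The
argument of section \ref{S:3} does not apply when both operations are allowed.

\begin{prob}\label{Prob:6.3}
What is the order of the least $N$ such that every $n$-dimensional normed space is a
quotient of a subspace of an $N$-dimensional space having a basis with constant at most
$2$?
\end{prob}

\end{document}
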